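# Ergodic hyperplane processes are Poisson or contain a finite-dimensional structure

Claude

*Autonomous unpublished manuscript*

Davidson conjectured that a stationary line process without parallel lines is a Cox process, and Kallenberg disproved this with a random lattice. We show that every ergodic counterexample, in any dimension, shares the finite-dimensional nature of Kallenberg's. Either an ergodic hyperplane process of finite intensity without parallel hyperplanes is Poisson, or there is a number $D$ such that, for every $k$, it contains $k$ hyperplanes whose normals lie in a deterministic set of Hausdorff dimension at most $D$. In particular, an ergodic hyperplane process whose local distributions are absolutely continuous is Poisson. No assumption on mixing, entropy, higher moments or conditional intensities is made. An example shows that mixing cannot replace absolute continuity.

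## 1. Introduction

This paper concerns stationary simple processes $\eta$ of hyperplanes in $\mathbb R^d$, $d\ge2$, with finite intensity. We ask how far such a process can differ from a Poisson process. Write $H(p,u)=\{z:\langle z,u\rangle=p\}$, where the normal $u=u(H)$ belongs to the upper hemisphere $\mathbb S^{d-1}_+$, and consider the following two conditions.

**Condition N.** *Almost surely, no two hyperplanes of $\eta$ are parallel.*

**Condition A.** *For every $k\ge1$ and every Lebesgue null set $Z\subset(\mathbb S_+^{d-1})^k$, almost surely there are no distinct $H_1,\dots,H_k\in\eta$ with $(u(H_1),\dots,u(H_k))\in Z$.*

Condition A implies Condition N. It holds if $\eta$ has product densities of all orders. It also holds if the law of the hyperplanes hitting any given ball is absolutely continuous with respect to that of an isotropic Poisson process. No bound on the densities is involved.

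We prove that *every ergodic hyperplane process satisfying Condition A is Poisson*. This follows from a dichotomy (Theorem 6.4). If $\eta$ is ergodic, satisfies Condition N and is not Poisson, then there are a number $D<\infty$ and deterministic Borel sets $Z_k\subset(\mathbb S^{d-1}_+)^k$ such that, for all $k\geq 1$,

$$\dim_H Z_k\le D\quad\text{and}\quad \mathbb P\big((u(H_1),\dots,u(H_k))\in Z_k\text{ for some distinct }H_1,\dots,H_k\in\eta\big)=1.\tag{1.1}$$

Thus a departure from the Poisson law forces arbitrarily many directions to be governed by a bounded number of parameters.

Heinrich, Schmidt and Schmidt [7, 8] proved central limit theorems for Poisson hyperplane tessellations, and contrasted their long-range dependence with the behaviour of weakly dependent tessellations. Whether there are other regular models of hyperplane tessellations is a question going back to the beginnings of stochastic geometry. Davidson [2] and Krickeberg [14] found that, in the absence of parallel lines, stationarity forces the second-order structure of a Cox process. Davidson conjectured that the process itself must be Cox, and Kallenberg [12] refuted this.

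Positive results have required control of the infinite configuration. Papangelou [17] and Kallenberg [11] obtained the Cox property from regularity of the conditional intensity given the rest of the process. For the ideal gas, whose trajectories form a process of lines in space-time, Eyink and Spohn [4] assumed finite entropy density; see also [6] for results under mixing assumptions. Condition A only concerns finitely many hyperplanes at a time. To our knowledge, it was not known to suffice even for $d=2$ and bounded product densities.

The proof studies weights on hyperplanes which nearly maximize a functional measuring the dependence between different directions. Such weights nearly solve a fixed point equation whose linearization is Hilbert–Schmidt, because two transversal slabs meet only once. It follows that enlarging the window by a fixed factor reveals only a bounded amount of new information about them. They therefore have polynomial complexity, and this leads to (1.1).

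We borrow the notion of slow entropy from [5, 13] and that of a sated extension from Austin [1]. The Hilbert–Schmidt mechanism was suggested by the rigidity theorem of Dvir, Garg, Oliveira and Solymosi [3] for configurations with many collinear triples. The splitting into a structured and a random part is analogous to that of Host and Kra [9]. No result of these papers is used.

Section 2 contains notation and second-order formulae. Section 3 derives (1.1) from polynomial complexity. The variational problem is introduced in Section 4, and its compactness properties are proved in Section 5. Section 6 contains the main theorem, and Section 7 discusses consequences and an example.

## 2. Preliminaries

### 2.1. Ergodic systems and joinings

A *system* is a standard Borel space $\Omega$ with a Borel action $(T_z)_{z\in\mathbb R^d}$ and an ergodic invariant probability measure $\mathbb P$. An *extension* is a system with an equivariant, measure preserving Borel map to $\Omega$. Functions on $\Omega$ are also regarded as functions on the extension. A *self-joining* is an invariant measure on $\Omega\times\Omega$ with both marginals $\mathbb P$.

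A *field* is a square integrable scalar or vector function $g$ on $\Omega$. Its $L^2$-norm is $\|g\|$, and its realizations are $g^\omega(z)=g(T_z\omega)$. We write $\mathbb A_r$ for the average over the centred ball $B_r$, and $\|\varphi\|_r^2=\mathbb A_r|\varphi|^2$.

We use the spatial ergodic theorem [19] in the following form. If $m(\omega,\mathrm du)$ is a random measure on a compact metric space with finite mean measure $\mu$, then almost surely

$$r^{-d}\iint\varphi(z/r,u)\,m(T_z\omega,\mathrm du)\,\mathrm dz\longrightarrow\iint\varphi\,\mathrm d\mu\,\mathrm dz\tag{2.1}$$

for all bounded, compactly supported $\varphi$ that are continuous almost everywhere. By Egorov's theorem, countably many such limits hold uniformly on a set of probability arbitrarily close to one. We call such a set *regular*, the limits being those used in the proof at hand. In particular, for a given field $g$ we can arrange that the functions $|g^\omega|^2$ are asymptotically uniformly integrable under $\mathbb A_r$.

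**Lemma 2.1.** *Let $X$ be a field and $\Theta$ a continuous function of at most quadratic growth. Suppose that $\Theta(X(\omega),X(\omega'))$ has non-positive mean under every ergodic self-joining. Then, on sets $\Omega'$ of probability arbitrarily close to one,*
$$\limsup_{r\to\infty}\ \sup_{\omega,\omega'\in\Omega'}\mathbb A_r\Theta(X^\omega,X^{\omega'})\le0 .$$

**Proof.** By Varadarajan's theorem [20], we may assume that $\Omega$ is compact metric and the action continuous. Choose continuous $X_k\to X$ in $L^2$. Take $\Omega'$ regular for a dense sequence of continuous functions, for the functions $|X-X_k|^2$, and for the uniform integrability of $|X|^2$.

Given $r_n\to\infty$ and $\omega_n,\omega_n'\in\Omega'$, the empirical laws of $(T_z\omega_n,T_z\omega'_n)$, $z\in B_{r_n}$, converge along a subsequence to a self-joining. Approximating $X$ by $X_k$ shows that the averages of $\Theta$ converge to its mean under this self-joining. That mean is non-positive, since almost every ergodic component is again a self-joining. □

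### 2.2. Weights and second-order formulae

Fix a compact subset $U$ of the open upper hemisphere. A *weight* is a Borel function $a:\Omega\times U\to\mathbb R$ with the following properties:

- $a(T_z\omega,u)=a(\omega,u)$ whenever $z\perp u$;
- for each $\omega$, the *profile* $p\mapsto a(T_{pu}\omega,u)$ is non-zero for only countably many $u$;
- $a(\cdot,u)=0$ almost surely for each fixed $u$.

Put $a_u^\omega(z)=a(T_z\omega,u)$ and
$$|a|_q^q=\mathbb E\sum_u|a(\cdot,u)|^q,\qquad Fa=\sum_ua(\cdot,u),\qquad Ja=Fa-\mathbb EFa .$$

Suppose that $\eta$ is defined on $\Omega$, with $\eta(T_z\omega)=\eta(\omega)-z$, and satisfies Condition N. Its intensity measure $\Lambda$ charges no single direction, since otherwise stationarity would give infinitely many parallel hyperplanes with positive probability. For a bounded Borel set $A\subset\mathbb R\times U$, let $a_A(\omega,u)$ be the indicator that $H(p,u)\in\eta(\omega)$ for some $(p,u)\in A$. This is a weight, and $Fa_A=\eta(A)$.

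Part (i) of the next lemma is a form of the observation of Davidson and Krickeberg.

**Lemma 2.2.** (i) *If $|a|_1,|b|_1<\infty$, then*
$$\mathbb E\sum_{u\ne u'}a(\cdot,u)b(\cdot,u')=\mathbb EFa\;\mathbb EFb .$$
*In particular, $\|Ja\|=|a|_2$.*

(ii) *Let $S,\tilde S$ be $\{0,1\}$-valued weights with $|S|_1,|\tilde S|_1<\infty$, whose directions lie in disjoint compact sets $V,\tilde V$. Let $M$ be a field with $|M|\le1$. On weights supported in $S$ and $\tilde S$, normed by $|\cdot|_2$, the form $(w,\tilde w)\mapsto\mathbb E[M\,Jw\,J\tilde w]$ is Hilbert–Schmidt. Its Hilbert–Schmidt norm is bounded in terms of $V$, $\tilde V$ and upper bounds for $|S|_1,|\tilde S|_1$.*

**Proof.** We may assume that $a,b\ge0$. Define measures on $\mathbb R\times U$ by
$$m^a_r=\sum_u a(T_{rpu}\omega,u)\,\mathrm dp\otimes\delta_u,$$
and let $\mu_a=\mathbb E\sum_ua(\cdot,u)\delta_u$. Apply (2.1) to the product of a test function of $(\langle z,u\rangle,u)$ and a bump function of the component of $z$ in $u^\perp$. This shows that $m_r^a\to\mathrm dp\otimes\mu_a$ vaguely, almost surely.

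If the directions of $a$ and $b$ lie in disjoint compact sets, then
$$\mathbb A_r\big((Fa)^\omega(Fb)^\omega\big)=\iint k\,\mathrm dm_r^a\,\mathrm dm_r^b .$$
Here $k$ is the $(d-2)$-volume of $H(p,u)\cap H(p',u')\cap B_1$, divided by $|B_1|\sin\angle(u,u')$. This kernel is bounded and has integral one in $(p,p')$. Letting $r\to\infty$ proves (i) in this case. The general case follows because $\mu_a$ has no atoms and $\{u\neq u'\}$ is a countable disjoint union of products of sets with disjoint closures.

For (ii), take finite orthonormal systems $(w_k)$ and $(\tilde w_l)$. In the same way,
$$\mathbb A_r\big(M^\omega(Fw_k)^\omega(F\tilde w_l)^\omega\big)=\iint k_r\,w_k\tilde w_l\,\mathrm dm_r^S\,\mathrm dm_r^{\tilde S},\qquad |k_r|\le k .$$
On $\{|p|\le1\}$, the mass of $m^S_r$ tends to $2|S|_1$, and the functions $w_k(T_{rpu}\omega,u)/\sqrt2$ are asymptotically orthonormal. The same holds for $\tilde S$. Bessel's inequality therefore bounds $\sum_{k,l}(\mathbb E[M\,Fw_k\,F\tilde w_l])^2$. Centring adds forms of rank one and bounded norm. □

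Two different realizations can be correlated only through hyperplanes that stay close to each other across the whole window.

**Lemma 2.3.** *Let $0\le a\le1$, $|a|_1<\infty$ and $\tau>0$. There is a $K$ such that, for $\omega,\omega'$ in a regular set and all large $r$,*
$$\mathbb A_r\sum_{|u-u'|\le K/r}a^\omega_ua^{\omega'}_{u'}\ \ge\ \mathbb A_r\big((Ja)^\omega(Ja)^{\omega'}\big)-\tau .$$

**Proof.** Let $\bar a$ be the average of $a(T_z\cdot,u)$ over $z$ in a ball so large that $\|F\bar a-|a|_1\|$ is small. The profiles satisfy $a_u-\bar a_u=(k*a_u)'$, with $k$ bounded and compactly supported. Let $0\le\varphi\le1$ be smooth, supported in $B_1$, and equal to one on most of $B_1$.

If $|u-u'|>K/r$, there is a unit vector $e\perp u'$ with $\langle e,u\rangle\ge c_UK/r$. Integration by parts along $e$ gives
$$\Big|\int\varphi(z/r)(a^\omega_u-\bar a^\omega_u)a^{\omega'}_{u'}\,\mathrm dz\Big|\le\frac{\|\nabla\varphi\|_\infty}{c_UK}\int_{B_r}(|k|*a_u^\omega)\,a_{u'}^{\omega'}\,\mathrm dz .$$
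The fields $F(|k|*a)$ and $Fa$ are square integrable. Summing, we see that the pairs with $|u-u'|>K/r$ contribute to $\mathbb A_r((Fa)^\omega(Fa)^{\omega'})$ at most
$$\mathbb A_r\big((F\bar a)^\omega(Fa)^{\omega'}\big)+O(1/K)+\mathbb A_r\big((1-\varphi(\cdot/r))(Fa)^\omega(Fa)^{\omega'}\big).$$
Choosing $\bar a$, $\varphi$ and $K$ in this order makes this at most $|a|_1^2+\tau/2$ for large $r$. Subtracting the means proves the claim. □

## 3. Fields of polynomial complexity

For $O\subset\Omega$, put $\operatorname{diam}_r(g,O)=\sup_{\omega,\omega'\in O}\|g^\omega-g^{\omega'}\|_r$. Let $\alpha(g)$ be the infimum of all $\delta>0$ with the following property. For every $\beta>0$, there are a set $\Omega'$ with $\mathbb P(\Omega')>1-\beta$ and numbers $r_0\ge2$ and $C$ such that, for each $R\ge r_0$, the set $\Omega'$ is covered by at most $R^C$ sets $O$ satisfying
$$\operatorname{diam}_r(g,O)\le\delta\qquad\text{for all }r\in[r_0,R].$$

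Intersecting covers shows that $\alpha$ is a seminorm, and the ergodic theorem gives $\alpha(g)\le2\|g\|$. Hence the scalar fields with $\alpha(g)=0$ form a closed subspace $\mathcal P$, which contains the constants.

**Proposition 3.1.** *Let $\eta$ satisfy Condition N. If some $Ja_A$ is not orthogonal to $\mathcal P$, then (1.1) holds.*

**Proof.** Write $a=a_A$, and choose $g\in\mathcal P$ with $\|g\|=1$ and $\mathbb E[g\,Ja]=2b>0$. Take a regular set $\Omega'$ of probability greater than $1/2$, and cover it by $R^C$ sets $O\subset\Omega'$ on which $\operatorname{diam}_R(g,O)$ is small. For large $R$, we then have
$$\mathbb A_R\big((Ja)^\omega g^{\omega'}\big)\ge b\qquad\text{for all }\omega,\omega'\in O.$$

Suppose that the realizations of $Ja$ at $N$ points of $O$ have pairwise inner products at most $b^2/4$. Pairing their sum with a realization of $g$ gives
$$N^2b^2\le2\big(2N|a|_2^2+N^2b^2/4\big),$$
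so $N$ is bounded. Maximal families of this kind form a list $\mathcal L_R\subset\Omega'$ of $O(R^C)$ points. For every $\omega\in\Omega'$, some $\omega'\in\mathcal L_R$ gives an inner product of at least $b^2/4$. By Lemma 2.3 and uniform integrability, the set
$$E=\Big\{z\in B_R:\sum_{|u-u'|\le K/R}a_u^\omega(z)a^{\omega'}_{u'}(z)>0\Big\}$$
occupies a proportion at least $b_1>0$ of $B_R$. The numbers $K$ and $b_1$ do not depend on $R$ or $\omega$.

Let $A\subset[-t,t]\times U$ and fix $k$. Choose $L$ so large that $k$ slabs of width $2t$ cover less than the proportion $b_1/2$ of $B_L$. For large $R$, a proportion at least $b_1/4$ of the points $z\in B_R$ satisfy $|E\cap(z+B_L)|\ge b_1|B_L|/2$. For each such $z$, at least $k$ hyperplanes of $\eta(\omega)$ hit $z+B_{L+t}$ and have normals within $K/R$ of normals of hyperplanes of $\eta(\omega')$ hitting the same ball. For a suitable constant $N_1$, at most $N_1$ hyperplanes of $\eta(\omega')$ hit $z+B_{L+t+2d}$, except for a proportion $b_1/8$ of the points $z$.

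Consider all $\omega'\in\mathcal L_R$ and $x\in\mathbb Z^d\cap B_{2R}$ for which at most $N_1$ hyperplanes of $\eta(\omega')$ hit $x+B_{L+t+d}$. Let $Y_R$ be the union of the coordinatewise $K/R$-neighbourhoods of all $k$-tuples of their normals. It is covered by $O(R^{C+d})$ sets of diameter $O(1/R)$. By stationarity and Fubini's theorem, with probability at least $b_1/16$ there are $k$ distinct hyperplanes of $\eta$ hitting $B_{L+t}$ whose normals form a point of $Y_R$.

Put $Z_k=\limsup_mY_{2^m}$, so that $\dim_HZ_k\le C+d$. Only finitely many hyperplanes hit $B_{L+t}$. Hence the event in (1.1) has positive probability, and it is almost sure by ergodicity. The exponent $C$ was chosen before $k$. □

## 4. A variational problem for weights

Fix $n\ge2$, disjoint compact sets $V_1,\dots,V_n\subset U$, and numbers $c_j\in[0,1]$, $\lambda\in(0,1]$ and $\sigma\in\{-1,1\}$. Choose a smooth, compactly supported function $\rho$ such that
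$$\rho(s)=1-s\ \text{ on }[0,1],\qquad\rho=0\ \text{ on }[2,\infty),\qquad|\rho|\le1\ \text{ on }[0,\infty),\qquad|\rho|\le1+1/n\ \text{ on }\mathbb R.$$
Its restriction to $[0,\infty)$ is taken to be independent of $n$. Put $W(s)=C_0(s-1)_+^2$, where $C_0=2\sup_{s\ge0}|\rho''(s)|$. Then $G\rho-W$ is concave on $[0,\infty)$ whenever $|G|\le3$.

These objects, together with $d$ and $U$, are called the *data*. The constants implicit in $\lesssim$ depend only on the data.

Let $\mathcal C_j$ be the convex set of weights with directions in $V_j$ such that $0\le a\le1$ and $|a|_1\le c_j$. For $a\in\mathcal C_j$, put $\hat a=c_j+Ja\ge Fa$. For fields $G$ and $\xi$ with $|G|\le3$, define
$$\Phi_{G,\xi}(a)=\mathbb E\big[G\rho(\hat a)-W(\hat a)+\xi\hat a\big]-\lambda|a|_{3/2}^{3/2},\qquad
\Gamma(a,a')=\mathbb E\sum_u\frac{(a-a')^2}{\sqrt{a\vee a'}}\ge|a-a'|_2^2 .$$
Convexity of $s^{3/2}$ gives
$$\Phi\Big(\frac{a+a'}2\Big)\ge\frac{\Phi(a)+\Phi(a')}2+\frac\lambda{16}\Gamma(a,a').$$
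Maximizing sequences are therefore Cauchy in $|\cdot|_2$. By Fatou's lemma, they converge to a maximizer $a\in\mathcal C_j$, and
$$\Phi_{G,\xi}(a)-\Phi_{G,\xi}(a')\ge\tfrac\lambda8\,\Gamma(a,a')\qquad\text{for all }a'\in\mathcal C_j.\tag{4.1}$$

**Lemma 4.1.** *Every system has an extension in which, for all $j$, $G$ and $\xi$, the maximum of $\Phi_{G,\xi}$ over $\mathcal C_j$ does not increase under any further extension.*

**Proof.** Countably many extensions of a system have a common extension, namely an ergodic component of their relatively independent joining. Given $\Omega_m$, we can thus choose an extension $\Omega_{m+1}$ attaining the supremum over all extensions, for every $j$ and for a dense sequence of pairs $(G,\xi)$ on $\Omega_m$. The maximum is Lipschitz in $(G,\xi)\in L^2\times L^2$, uniformly over extensions. Hence the inverse limit of the $\Omega_m$ has the stated property. □

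From now on, we work in such an extension. For fields $g,\xi$ with $n$ components, put
$$G_i(g)=\sigma\prod_{j\ne i}\rho(g_j).$$
The *response* to $(g,\xi)$ is $a=(a_1,\dots,a_n)$, where $a_i$ maximizes $\Phi_{G_i(g),\xi_i}$ over $\mathcal C_i$.

Telescoping the product gives, for real vectors $g,g',f,f'$,
$$(G_i(g)-G_i(g'))(\rho(f_i)-\rho(f_i'))=\sum_{j\ne i}M_{ij}\,(g_j-g_j')(f_i-f_i').$$
Up to its sign, $M_{ij}=M_{ij}(g,g',f,f')$ is a product of two divided differences of $\rho$ and of values of $\rho$. It is Lipschitz and satisfies
$$|M_{ij}|\lesssim(1+|g_j|+|f_i|)^{-1},\qquad|M_{ij}(g_j-g_j')(f_i-f'_i)|\lesssim1.\tag{4.2}$$

**Lemma 4.2.** *Let $a,a'$ be the responses to $(g,\xi)$ and $(g',\xi')$, and put $f=\hat a$, $f'=\hat a'$. There is a constant $C$, depending only on the data, such that for $0<\kappa\le1$,*
$$\|f-f'\|^2\le C\sum_{i\ne j}\mathbb E\big[M_{ij}(g_j-g'_j)(f_i-f_i')\big]+C\|\xi-\xi'\|^2,\tag{4.3}$$
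$$\|f-f'\|^2+\kappa^{-1/2}\sum_i\|J(a_i\wedge\kappa)-J(a_i'\wedge\kappa)\|^2\le C\big(\|g-g'\|^2+\|\xi-\xi'\|^2\big).\tag{4.4}$$
*For fixed $(g,\xi)$, the same inequalities hold between the realizations at $\omega$ and $\omega'$, with $\mathbb A_r$ in place of $\mathbb E$. The additive error tends to zero as $r\to\infty$, uniformly on sets of probability arbitrarily close to one.*

**Proof.** Adding (4.1) for $a_i$ and for $a'_i$ gives
$$\frac\lambda4\sum_i\Gamma(a_i,a_i')\le\sum_{i\ne j}\mathbb E\big[M_{ij}(g_j-g'_j)(f_i-f_i')\big]+\|\xi-\xi'\|\,\|f-f'\| .$$
Now use Lemma 2.2(i) and the elementary inequality
$$(a\wedge\kappa-a'\wedge\kappa)^2\le2\sqrt\kappa\,\frac{(a-a')^2}{\sqrt{a\vee a'}}.$$
By Lemma 4.1, responses remain responses in every ergodic self-joining. The last assertion therefore follows from Lemma 2.1. □

Fix $\xi\in\mathcal P^n$, and define $\Psi g=\hat a$, where $a$ is the response to $(g,\xi)$. By (4.4), $\Psi$ is Lipschitz. It will be essential that the constants depending only on the data do not depend on $\xi$.

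## 5. Compactness of the response map

For $0<\kappa\le1$, let $\chi_\kappa$ be a Lipschitz function with values in $[0,1]$ which vanishes on $[0,\kappa/4]$ and equals one on $[\kappa/2,1]$. For $a,a^\circ\in[0,1]$, put
$$\psi_\kappa(a,a^\circ)=\chi_\kappa(a^\circ)\big((a-\kappa)_+-(a^\circ-\kappa)_+\big).$$
Then
$$a-a^\circ=(a\wedge\kappa-a^\circ\wedge\kappa)+\psi_\kappa(a,a^\circ)+\varepsilon_\kappa,\qquad0\le\varepsilon_\kappa\le\tfrac2\kappa(a-a^\circ)^2 .\tag{5.1}$$
For any countable family of such pairs, the Cauchy–Schwarz inequality gives
$$\sum|\psi_\kappa(a,a^\circ)|\le\Big(\frac4\kappa\sum a^\circ\Big)^{1/2}\Big(\sum(a-a^\circ)^2\Big)^{1/2}.\tag{5.2}$$

Throughout this section, $\theta\in(0,1)$ is a small parameter, $\kappa=\theta^4$ and $\tilde\kappa=\theta^{16}$. The following lemma linearizes the right-hand side of (4.3).

**Lemma 5.1.** *On any probability space, let $g,g',g^\circ,f,f',f^\circ$ be random vectors. Fix $i\ne j$, and put $x=g_j-g'_j$ and $\tilde x=f_i-f_i'$. Suppose that*
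$$Y\ge|g-g^\circ|+|g'-g^\circ|+|f-f^\circ|+|f'-f^\circ|,\qquad1\le t\le1+|g^\circ_j|+|f_i^\circ|+Y .$$
*Let $A\ge\theta^{-3}$ and $\gamma\le1$ be constants. Assume that, on $\{t\le1/\theta\}$,*
$$|\Delta|\lesssim\theta^{-3}s,\qquad|x-\Delta|\lesssim e+As^2,\qquad|\tilde\Delta|\lesssim A\tilde s,\qquad|\tilde x-\tilde\Delta|\lesssim\tilde e+A\tilde s^2,$$
*where $s,\tilde s,e,\tilde e$ are non-negative and*
$$\|Y\|,\|s\|,\|\tilde s\|\lesssim\delta,\qquad\|e\|\lesssim\theta\delta,\qquad\|\tilde e\|\lesssim\theta^4\delta,\qquad\|s\tilde s\|\lesssim\gamma\delta .$$
*Then, with $M^\circ=M_{ij}(g^\circ,g^\circ,f^\circ,f^\circ)\mathbf 1_{\{t\le1/\theta\}}$,*
$$\big|\mathbb E[M_{ij}x\tilde x-M^\circ\Delta\tilde\Delta]\big|\lesssim(\theta+A^2\gamma)\delta^2 .$$

**Proof.** On $\{t>1/\theta\}$, we have $|M_{ij}x\tilde x|\lesssim\theta Y^2$. This follows from the first bound in (4.2) if $Y<t/4$, and from the second otherwise.

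On $\{t\le1/\theta\}$, the difference equals
$$(M_{ij}-M^\circ)\Delta\tilde\Delta+M_{ij}\Delta(\tilde x-\tilde\Delta)+M_{ij}(x-\Delta)\tilde x .$$
The first term is $\lesssim A^2Ys\tilde s$, and the second is $\lesssim\theta^{-3}s\tilde e+A^2s\tilde s^2$. For the third, we have $|x-\Delta|\lesssim e+\min(As^2,Y+\theta^{-3}s)$. Hence it is
$$\lesssim eY+(Y+\theta^{-3}s)\tilde e+A^2s^2(\tilde s+\tilde s^2).$$
The Cauchy–Schwarz inequality completes the proof. □

We first compare the responses to several fields.

**Proposition 5.2.** *There are $m\in\mathbb N$ and $\delta_*>0$, depending only on the data, with the following property. Let $0<\delta_k=2^k\delta_0\le\delta_*$ and $\|h_k-h^\circ\|\le2\delta_k$ for $k=1,\dots,m$. Then, for some $k<l$, the field*
$$w=\frac{\delta_l\Psi h_k-\delta_k\Psi h_l}{\delta_l-\delta_k}$$
*satisfies $\|\Psi^2w-\Psi^3h^\circ\|\le\delta_k/2$.*

**Proof.** Let $a^\circ,a^k,b^\circ,b$ be the responses to $h^\circ,h_k,g^\circ,w$, where $g^\circ=\Psi h^\circ$. Put $f^\circ=\Psi g^\circ$. For a pair $k<l$ to be chosen, put
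$$\delta=\delta_k,\qquad v_k=\frac{\delta_l}{\delta_l-\delta_k},\qquad v_l=\frac{\delta_k}{\delta_l-\delta_k}.$$
Then $v_k\delta_k=v_l\delta_l\le2\delta$, $v_l\ge2^{-m}$ and
$$w-g^\circ=v_kJ(a^k-a^\circ)-v_lJ(a^l-a^\circ).$$

Fix $i\ne j$, and put $\psi^k=\psi_\kappa(a^k_j,a^\circ_j)$. We apply Lemma 5.1 to $(g,g')=(w,g^\circ)$ and $(f,f')=(\Psi w,f^\circ)$, with
$$t=1+g_j^\circ+f_i^\circ,\qquad\Delta=J(v_k\psi^k-v_l\psi^l),\qquad\tilde\Delta=J\psi_{\tilde\kappa}(b_i,b_i^\circ).$$
Writing $Q(a)=F(a^2)+|a|_2^2$, take
$$s^2=v_k^2Q(a^k_j-a_j^\circ)+v_l^2Q(a_j^l-a_j^\circ),\qquad\tilde s^2=Q(b_i-b_i^\circ).$$
Let $e$ and $\tilde e$ be the absolute values of the contributions of the first term in (5.1).

By (4.4), (5.1) and (5.2), the hypotheses hold with $A=2^m\theta^{-16}$ and $\gamma=\delta$. Here $\|s\tilde s\|=\|s\|\,\|\tilde s\|\lesssim\delta^2$ by Lemma 2.2(i).

The weights $\psi^k/\delta_k$ have norm $\lesssim1$ and are supported in $\{a_j^\circ>\kappa/4\}$. The weight defining $\tilde\Delta$ has norm $\lesssim\delta$ and is supported in $\{b^\circ_i>\tilde\kappa/4\}$. By Lemma 2.2(ii), the form given by $M^\circ$ on these supports defines an operator whose Hilbert–Schmidt norm is bounded in terms of $\theta$ and the data. This operator does not depend on $k$ or $l$.

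The image of a unit ball under an operator of bounded Hilbert–Schmidt norm has uniformly bounded covering numbers. Thus, for $m=m(\theta)$ large, some $k<l$ give images of $\psi^k/\delta_k$ and $\psi^l/\delta_l$ at distance at most $\theta$, simultaneously for all $i\ne j$. For this pair, $|\mathbb E[M^\circ\Delta\tilde\Delta]|\lesssim\theta\delta^2$, and (4.3) gives
$$\|\Psi w-f^\circ\|^2\lesssim(\theta+A^2\delta)\delta^2 .$$
Apply $\Psi$ once more, and choose $\theta$, $m$ and $\delta_*$ in this order. □

We next compare realizations of a single field. Their hyperplanes have different directions, which must first be matched.

**Proposition 5.3.** *For each $\varepsilon>0$, there is $\delta(\varepsilon)>0$, depending only on $\varepsilon$ and the data, with the following property. Let $h$ be a field, $0<\delta\le\delta(\varepsilon)$ and $\beta>0$. There are $N$, $r_0$ and a set $\Omega'$ with $\mathbb P(\Omega')>1-\beta$ such that, for $r\ge r_0$, every $O\subset\Omega'$ satisfying*
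$$\operatorname{diam}_r(h,O)\le\delta,\qquad\operatorname{diam}_r(\xi,O)\le\delta^2$$
*is covered by $N$ sets $O'$ with $\operatorname{diam}_r(\Psi^2h,O')\le\varepsilon\delta$.*

**Proof.** Let $a$ be the response to $h$ and $\tilde a$ the response to $g=\Psi h$, and put $f=\Psi g$. It suffices to find $N$ such that, among any $N$ points of $O$, two satisfy $\|f^\omega-f^{\omega'}\|_r\le\varepsilon\delta/2$. A maximal separated subset then provides the cover. Fix $N$ such points and a reference point $\omega^\circ\in O$, to which the superscript $\circ$ refers.

We shall choose $\theta$ in terms of $\varepsilon$, and then $\delta(\varepsilon)$. The auxiliary parameters in the following steps are chosen afterwards and may depend on $\delta$, $h$, $\xi$ and $\beta$. An error is called *negligible* if these choices make it arbitrarily small, uniformly on a regular set $\Omega'$ and for large $r$. The symbols $O(\cdot)$ and $o(\cdot)$ refer to $r\to\infty$ with these parameters fixed.

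By Lemma 4.2, the diameters of $g$ and $f$ on $O$ are $\lesssim\delta$. Those of $J(a_j\wedge\kappa)$ and $J(\tilde a_j\wedge\tilde\kappa)$ are $\lesssim\theta\delta$ and $\lesssim\theta^4\delta$, respectively.

*Step 1: smoothing.* Convolve $a_j$ with a smooth probability density of small support, subtract a small positive constant, and take the positive part. This gives a weight $b_j\in\mathcal C_j$ with Lipschitz profiles and with $|a_j-b_j|_1$ as small as desired. The number of directions whose profile does not vanish on a given ball has finite mean, since each of them carries a definite amount of $a_j$ in a larger ball.

By Lemma 2.2(i), replacing $a_j$ by $b_j$ changes $Fa_j$ and $F(a_j\wedge\kappa)$ negligibly. Define $\tilde b_j$ from $\tilde a_j$ in the same way. In Steps 2–4, $b$ denotes any of these $2n$ weights.

*Step 2: matching directions.* Project $U$ to $\mathbb R^{d-1}$, and partition it by a randomly shifted grid of cubes $I$ of side $K'/r$. Here $K'$ is much larger than the constant $K$ of Lemma 2.3. Put
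$$b_I^\omega=\sum_{u\in I}b^\omega_u,\qquad D_I^\omega=b_I^\omega-b_I^\circ .$$
The grid separates two directions at distance at most $K/r$ with probability $\lesssim K/K'$. By Markov's inequality and Lemma 2.3, there is a shift such that at least half of the $N$ points satisfy, for all $2n$ weights,
$$\sum_I\mathbb A_r(b_I^\omega b_I^\circ)\ge\mathbb A_r\big((Jb)^\omega(Jb)^\circ\big)-\text{negligible}.$$
We retain only these points.

For fixed $\zeta>0$ and large $r$,
$$\sum_I\|b^\omega_I\|_r^2\le\mathbb A_r\sum_{|u-u'|\le\zeta}b_u^\omega b_{u'}^\omega.$$
The ergodic limit of the right-hand side tends to $|b|_2^2=\|Jb\|^2$ as $\zeta\to0$. Expanding the square, we obtain
$$\sum_I\|D_I^\omega\|_r^2\le\|(Jb)^\omega-(Jb)^\circ\|_r^2+\text{negligible}\lesssim\delta^2 .\tag{5.3}$$

*Step 3: discarding slabs.* For each cube $I$ meeting the relevant set $V_j$, fix $u_I\in I\cap V_j$. Divide $\mathbb R^d$ into slabs $S$ normal to $u_I$ whose width $L$ is a large multiple of $K'$. Let $S^+$ be the concentric slab of width $3L$. Define $\ell$ by $\ell^{d+1/2}=\delta^2$.

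Call $S$ *short* if it contains a point with $|\langle z,u_I\rangle|\ge(1-\ell^2)r$. Call it *bad* for $\omega$ if, in the realization at $\omega$ or in that at $\omega^\circ$, two different directions in $I$ have profiles not vanishing on $S^+\cap B_r$. All other slabs are *good* for $\omega$.

The square of the contribution of short slabs to $(Fb)^\omega(z)$ is at most
$$(Fb)^\omega(z)\sum_ub_u^\omega(z)\mathbf 1\{|\langle z,u\rangle|\ge(1-2\ell^2)r\}.$$
By (2.1), its average is $\lesssim\ell^{d+1}$, the order of the volume of a cap of height $2\ell^2$. This contribution therefore has norm $\lesssim\ell^{1/4}\delta$.

Suppose that $z\in B_r$ lies in a bad slab. Then, at $\omega$ or at $\omega^\circ$, two directions at distance at most $\zeta$ have profiles not vanishing on $z+B_{4L}$. By Step 1, the probability of this event tends to zero with $\zeta$. By uniform integrability, bad slabs make a negligible contribution. Both estimates also apply to $(Fb)^\circ$.

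Only $O(r)$ slabs that are not short carry a non-zero $b_I^\omega$. Indeed, each of them has volume at least a constant times $r^{d-1}$ in $B_r$. At every point $z$ of that volume, it contributes one to the number of directions whose profile does not vanish on $z+B_{4L}$. This number has bounded average.

*Step 4: transversality.* For a good slab $S$, the function $D_I^\omega$ agrees on $S^+\cap B_r$ with
$$D(z)=\varphi(\langle z,u\rangle)-\varphi^\circ(\langle z,u^\circ\rangle),$$
where $u,u^\circ\in I$ and $\varphi,\varphi^\circ$ are Lipschitz. Write $z=pu_I+y$ with $y\perp u_I$. Let $\varrho_S$ be the largest radius such that $S^+\cap\{|y|\le\varrho_S\}\subset B_r$. For large $r$, we have $\varrho_S\ge\ell r$, and $|y|\le3\varrho_S/2$ on $S\cap B_r$.

Let $z\in S$ with $|y|\le2\varrho_S$. Take $y_1,y_3\in u_I^\perp$ within distance $\varrho_S/6$ of $y/3$. Let $z_1,z_3$ be the points with projections $y_1,y_3$ such that $z_1-z\perp u$ and $z_3-z\perp u^\circ$. Put $z_2=z_1+z_3-z$. Then
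$$D(z)=D(z_1)-D(z_2)+D(z_3).$$
The projections of $z_1,z_2,z_3$ have length at most $\varrho_S$. Their heights differ from $p$ by amounts which are independent of $p$ and at most $L$. Squaring, integrating in $p$, and averaging over $y_1,y_3$ gives
$$\sup_{|y|\le2\varrho_S}\int_{\{p:\,pu_I\in S\}}D(pu_I+y)^2\,\mathrm dp\lesssim\varrho_S^{1-d}E_S,\qquad E_S=\int_{S^+\cap B_r}(D_I^\omega)^2 .\tag{5.4}$$
By (5.3), $\sum_SE_S\lesssim r^d\delta^2$.

Now let $S,\tilde S$ be good slabs belonging to $b_j,\tilde b_i$ with $i\ne j$, possibly for different retained points. Their intersection is the product of a bounded parallelogram and a $(d-2)$-flat. The parallelograms meeting $B_r$ are indexed by a set of measure $\lesssim(\varrho_S\wedge\varrho_{\tilde S})^{d-2}$. The $y$-gradient of $D$ is $O(1/r)$, so on each parallelogram $D$ differs by $o(1)$ from a function of $p$. The same holds for $\tilde D$. Using the two heights as coordinates, (5.4) yields
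$$\int_{S\cap\tilde S\cap B_r}D^2\tilde D^2\lesssim(\ell r)^{-d}E_SE_{\tilde S}+o(r^{d-2}).$$

Put $s_\omega^2=\sum_{S\text{ good}}\mathbf 1_S(D_I^\omega)^2$ for $b_j$, and define $\tilde s_\omega$ likewise for $\tilde b_i$. Summation over the $O(r^2)$ non-zero pairs, together with (5.3), gives
$$\|s_\omega\|_r,\ \|\tilde s_\omega\|_r\lesssim\delta,\qquad\|s_\omega\tilde s_{\omega'}\|_r\lesssim\ell^{-d/2}\delta^2=\ell^{1/4}\delta .\tag{5.5}$$

*Step 5: linearization.* For $b=b_j$, put
$$\Delta^\omega=\sum_{S\text{ good for }\omega}\mathbf 1_S\,\psi_\kappa(b_I^\omega,b_I^\circ).$$
Define $\tilde\Delta^\omega$ from $\tilde b_i$ and $\tilde\kappa$ in the same way. For retained points $\omega,\omega'$, apply Lemma 5.1 on $(B_r,\mathbb A_r)$ to the realizations of $g$ and $f$ at $\omega,\omega',\omega^\circ$. Take
$$\Delta=\Delta^\omega-\Delta^{\omega'},\qquad s^2=s^2_\omega+s_{\omega'}^2,\qquad t=1+(Fb_j)^\circ+(F\tilde b_i)^\circ,$$
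and define $\tilde\Delta$ and $\tilde s$ analogously. The smoothing errors at $\omega^\circ$ are included in $Y$.

On a good slab, at most one direction contributes in each realization. Hence the first terms in (5.1) add up to a difference of realizations of $J(a_j\wedge\kappa)$, apart from the errors of Steps 1 and 3. Let $e$ be the sum of the absolute values of these differences and errors, and define $\tilde e$ likewise.

If $\ell^{1/4}\le\theta^4$, then (5.1), (5.2) and (5.5) verify the hypotheses of Lemma 5.1 with $A=\theta^{-16}$ and $\gamma=\ell^{1/4}$. The version of (4.3) for realizations gives
$$\|f^\omega-f^{\omega'}\|_r^2\lesssim\sum_{i\ne j}|\mathbb A_r(M^\circ\Delta\tilde\Delta)|+(\theta+\theta^{-32}\ell^{1/4}+\delta^2)\delta^2 .\tag{5.6}$$
Choose $\theta$ and then $\delta(\varepsilon)$ so that the last term, including the implicit constant, is at most $\varepsilon^2\delta^2/8$.

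*Step 6: choice of a pair.* The summands of $\Delta^\omega$ vanish outside a fixed family of $O(r)$ slabs determined by $\omega^\circ$. In the coordinates $(p,y/r)$ of its slab, each summand is bounded by one and has Lipschitz constant $O(1)$. By the Arzelà–Ascoli theorem, it is uniformly close to one of finitely many model functions, whose number does not depend on $r$. The same holds for $\tilde\Delta^\omega$.

Two transversal slabs intersect in volume $O(r^{d-2})$ within $B_r$. Replacing all summands by models therefore changes $\mathbb A_r(M^\circ\Delta\tilde\Delta)$ negligibly. After the replacement, this quantity has the form
$$\big\langle v^\omega-v^{\omega'},\ \mathcal K(\tilde v^\omega-\tilde v^{\omega'})\big\rangle .$$
Here the vectors record the chosen models, and have $O(r)$ entries in $\{0,r^{-1/2}\}$. The matrix $\mathcal K$ has entries $O(1/r)$ and does not depend on $\omega$ or $\omega'$.

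The norms of the vectors and the Hilbert–Schmidt norm of $\mathcal K$ are thus bounded independently of $r$. For large $N$, also independent of $r$, two retained points make $\mathcal K(\tilde v^\omega-\tilde v^{\omega'})$ as small as desired for all $i\ne j$. Together with (5.6), this completes the proof. □

## 6. The dichotomy for ergodic hyperplane processes

We first translate Proposition 5.3 into statements about $\alpha$.

**Lemma 6.1.** *For every field $h$:*

(i) $\alpha(\Psi h)\lesssim\alpha(h)$;

(ii) $\alpha(\Psi^2h)\le2^{d/2}\varepsilon\,\alpha(h)$ *if* $\alpha(h)<\delta(\varepsilon)$;

(iii) $\alpha(h)\lesssim\gamma$ *if* $\|\Psi^2h-h\|\le\gamma$ *and* $0<16\gamma\le\delta(1/4)$.

**Proof.** Since $\alpha(\xi)=0$, any cover can be refined, at polynomial cost, so that $\xi$ has arbitrarily small diameter at all scales in $[r_0,2R]$. Part (i) then follows from (4.4) for realizations.

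For (ii), start with a cover for $h$, and apply Proposition 5.3 at each scale $2^kr_0\le2R$. This multiplies the number of sets by at most $N^{\log_2(2R)}$, which is polynomial in $R$. At intermediate scales, use $\|\cdot\|_r\le2^{d/2}\|\cdot\|_{r'}$ for $r\le r'\le2r$.

For (iii), put $\delta=8\gamma$. Choose $q\in(1,2)$ so close to one that, on a regular set and for $r\ge r_0$,
$$\|(\Psi^2h-h)^\omega\|_r\le2\gamma,\qquad\|h^\omega\mathbf 1_{B_{qr}\setminus B_r}\|_{qr}\le\gamma .$$
By tightness in $L^2(B_{r_0})$, after removing a set of small probability there is a finite cover by sets with $\operatorname{diam}_{r_0}(h,O)\le\delta$. Refine it for $\xi$ as above.

If $\operatorname{diam}_r(h,O)\le\delta$, then $\operatorname{diam}_{qr}(h,O)\le2\delta$. By Proposition 5.3 with $\varepsilon=1/4$, the set $O$ splits into $N$ parts on which $\Psi^2h$ has diameter at most $\delta/2$ at scale $qr$. On these parts, $h$ has diameter at most $\delta/2+4\gamma=\delta$. Iterating up to scale $R$ takes $O(\log R)$ steps, and gives $\alpha(h)\le2^{d/2}\delta$. □

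A small value of $\alpha(h)$ does not by itself imply that $h$ is close to $\mathcal P^n$. For approximate fixed points, Proposition 5.2 provides this conclusion.

**Lemma 6.2.** *There is $\gamma_0>0$, depending only on the data, such that $\|\Psi h-h\|\le\gamma\le\gamma_0$ implies $\operatorname{dist}(h,\mathcal P^n)\lesssim\gamma$.*

**Proof.** We may assume that $\gamma>0$. Since $\Psi$ is Lipschitz, $\|\Psi^kh-h\|\le C_1\gamma$ for $k\le3$, with $C_1$ depending only on the data. Hence $\alpha(h)\lesssim\gamma$ by Lemma 6.1(iii). The function
$$\phi(s)=\inf\{\|h-h'\|:\alpha(h')\le s\},\qquad s>0,$$
is convex, non-increasing and continuous, and vanishes for $s\ge\alpha(h)$. The sublevel sets of $\alpha$ are weakly closed, so weak compactness gives $\phi(0+)=\operatorname{dist}(h,\mathcal P^n)$.

Take $m$ from Proposition 5.2, put $\delta_k=2^{k+1}C_1\gamma$, and suppose that $\phi(0+)>\delta_m$. There are $\alpha(h)>s_1>\dots>s_m>0$ with $\phi(s_k)=\delta_k$. Choose $h_k$ with $\alpha(h_k)\le s_k$ and $\|h_k-h\|\le2\delta_k$. For small $\gamma_0$, Proposition 5.2 gives $k<l$ and $w$ such that
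$$\|\Psi^2w-h\|\le\delta_k/2+C_1\gamma<\delta_k .$$

On the other hand, $\alpha(w)\lesssim s_k\lesssim\gamma$ by Lemma 6.1(i). For small $\gamma_0$, Lemma 6.1(ii) then gives $\alpha(\Psi^2w)\le s_k$. This contradicts $\phi(s_k)=\delta_k$. □

For $a\in\mathcal C_1\times\dots\times\mathcal C_n$, define
$$\mathcal E(a)=\sigma\,\mathbb E\prod_j\rho(\hat a_j)-\sum_j\Big(\mathbb EW(\hat a_j)+\lambda|a_j|_{3/2}^{3/2}\Big).$$

**Proposition 6.3.** *If $Ja_j\perp\mathcal P$ for all $j$, then $\mathcal E(a)\le\sigma\prod_j(1-c_j)$.*

**Proof.** Let $\Pi$ be the orthogonal projection onto $\mathcal P$, and let $B>0$ and $0<\gamma<1$. Choose $a^\circ$ within $\gamma^2$ of the supremum of
$$b\longmapsto\mathcal E(b)-B\sum_j\|\Pi Jb_j\|^2 ,$$
and put $h=\hat a^\circ$. Since $\mathcal E\le1$ and $\mathcal E(0)\ge-1$, we have $B\|\Pi Ja_j^\circ\|^2\le3$ for each $j$.

With all other components fixed at $a^\circ$, this functional equals $\Phi_{G_j(h),0}(b_j)-B\|\Pi Jb_j\|^2$ up to a constant. As in (4.1), it has a maximizer $a_j^*$, and $|a_j^*-a_j^\circ|_2\lesssim\gamma$. Differentiate the quadratic term along segments starting at $a_j^*$, and use the concavity of $\Phi$. This shows that $a_j^*$ also maximizes $\Phi_{G_j(h),\xi_j}$, where
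$$\xi_j=-2B\,\Pi Ja_j^*\in\mathcal P .$$

For this choice of $\xi$, we therefore have $\|\Psi h-h\|\lesssim\gamma$. For small $\gamma$, Lemma 6.2 gives $\|(1-\Pi)Ja_j^\circ\|\lesssim\gamma$. Hence $\|Ja_j^\circ\|\lesssim\gamma+B^{-1/2}$. Since $a$ incurs no penalty,
$$\mathcal E(a)\le\mathcal E(a^\circ)+\gamma^2\le\sigma\prod_j\rho(c_j)+C(\gamma+B^{-1/2}),$$
where $C$ depends only on the data. Let $\gamma\to0$ and $B\to\infty$. □

**Theorem 6.4.** *Let $\eta$ be a stationary ergodic hyperplane process in $\mathbb R^d$, $d\ge2$, with finite intensity, which satisfies Condition N. Then $\eta$ is a Poisson process, or there are $D<\infty$ and Borel sets $Z_k$ such that (1.1) holds for every $k\ge1$.*

*In particular, every stationary ergodic hyperplane process of finite intensity satisfying Condition A is Poisson.*

**Proof.** Suppose that the second alternative fails. Choose coordinates so that the directional distribution does not charge the equator. Let $U$ be a compact subset of the open upper hemisphere, and let $A\subset\mathbb R\times U$ be bounded and Borel.

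Since $\Lambda$ charges no direction, for each large $n$ there are disjoint compact sets $V_1,\dots,V_n\subset U$ such that $A_j=A\cap(\mathbb R\times V_j)$ and $c_j=\Lambda(A_j)$ satisfy
$$c_j\le\Lambda(A)/n\le1,\qquad\sum_jc_j\ge\Lambda(A)-1/n .$$
Fix $\lambda$ and $\sigma$, and pass to the extension of Lemma 4.1. The weights $a_j=a_{A_j}$ belong to $\mathcal C_j$ and satisfy $\hat a_j=\eta(A_j)$. By Proposition 3.1, $Ja_j\perp\mathcal P$.

Now $\rho(\eta(A_j))=\mathbf 1_{\{\eta(A_j)=0\}}$ and $|a_j|_{3/2}^{3/2}=c_j$. By Lemma 2.2(i),
$$\mathbb EW(\eta(A_j))\le C_0\,\mathbb E\big[\eta(A_j)(\eta(A_j)-1)\big]=C_0c_j^2 .$$
Proposition 6.3, applied with both signs $\sigma$, yields
$$\Big|\mathbb P\Big(\eta\Big(\bigcup_jA_j\Big)=0\Big)-\prod_j(1-c_j)\Big|\le C_0\sum_jc_j^2+\lambda\Lambda(A).$$
Letting $\lambda\to0$ and $n\to\infty$ gives $\mathbb P(\eta(A)=0)=\mathrm e^{-\Lambda(A)}$. This identity extends to all Borel sets by monotone limits. By Rényi's theorem (see [15], Chapter 6), a simple point process with these void probabilities, for a diffuse $\sigma$-finite measure $\Lambda$, is Poisson.

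Finally, $Z_k$ is a Lebesgue null set when $k(d-1)>D$. Thus Condition A excludes the second alternative. □

## 7. Consequences and an example

By Theorem 6.4, the limit theorems for Poisson hyperplane tessellations in [7] and [8], Section 4, apply to every ergodic hyperplane process of positive finite intensity satisfying Condition A. The variance of its total surface content in $B_r$ has order $r^{2d-1}$. Hence no such process satisfies the weak dependence Condition G of [8].

For $d=2$, the lines can be read as trajectories of free particles on the real line. Consider a state of this ideal gas which is stationary and ergodic under space-time translations, with finite particle density and finite mean speed. If the velocities of any finite number of particles avoid Lebesgue null sets, in the sense of Condition A, then the state is Poisson. No assumption on the entropy is needed.

Mixing cannot replace Condition A. The following example is a variant of Kallenberg's construction [12], related to the Farey point processes of Marklof [16].

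**Proposition 7.1.** *For each $d\ge2$, there is a motion-invariant, mixing hyperplane process of finite intensity which satisfies Condition N and is not Poisson.*

**Proof.** Let $\mathcal G$ be a Haar distributed unimodular lattice in $\mathbb R^d\times\mathbb R$. Let $\eta$ consist of the hyperplanes $\{z:\langle z,q\rangle=p\}$, where $\pm(q,p)$ runs through the primitive vectors of $\mathcal G$ with $0<|q|\le1$. The hyperplanes hitting a ball correspond to lattice vectors in a bounded set. Their mean number is finite by Siegel's formula [18], according to which the non-zero lattice vectors have Lebesgue measure as their intensity measure.

Rotations and translations of $\eta$ are induced by elements of $\mathrm{SL}_{d+1}(\mathbb R)$, the translations by $(q,p)\mapsto(q,p-\langle z,q\rangle)$. This group acts in a mixing way on the space of unimodular lattices by the Howe–Moore theorem [10]. Hence $\eta$ is motion-invariant and mixing.

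For two fixed linearly independent integer vectors, the matrices giving them parallel $q$-components form a null set. This proves Condition N. With positive probability, a basis of $\mathcal G$ contains vectors $v_1,v_2$ whose $q$-components are shorter than $1/2$. The three hyperplanes belonging to $v_1$, $v_2$ and $v_1+v_2$ then contain a common $(d-2)$-flat. This has probability zero for a stationary Poisson process. □

In this example, every $k$-tuple of normals lies in a countable union of smooth images of open subsets of $\mathrm{SL}_{d+1}(\mathbb R)$. Thus (1.1) holds with $D=d(d+2)$.

For a non-ergodic process of finite intensity satisfying Condition N, Theorem 6.4 applies to almost every ergodic component. The process is therefore Cox unless (1.1) holds for a set of components of positive probability, with $D$ and $Z_k$ depending on the component. We do not claim that Condition A passes from a process to its components. The proof also gives no bound on $D$, and leaves open whether the finite-dimensional structures must come from lattices.

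## References

[1] Austin, T. (2015). Pleasant extensions retaining algebraic structure, I. *J. Anal. Math.* **125** 1–36.

[2] Davidson, R. (1974). Construction of line processes: second-order properties. In *Stochastic Geometry* (E.F. Harding and D.G. Kendall, eds.). Wiley.

[3] Dvir, Z., Garg, A., Oliveira, R. and Solymosi, J. (2018). Rank bounds for design matrices with block entries and geometric applications. *Discrete Anal.*, Paper 5.

[4] Eyink, G.L. and Spohn, H. (2000). Space-time invariant states of the ideal gas with finite number, energy, and entropy density. In *On Dobrushin's Way*. Amer. Math. Soc.

[5] Ferenczi, S. (1997). Measure-theoretic complexity of ergodic systems. *Israel J. Math.* **100** 189–207.

[6] Ferrari, P.A. and Olla, S. (2025). Multitime fields and hard rod scaling limits. arXiv:2511.05230.

[7] Heinrich, L., Schmidt, H. and Schmidt, V. (2006). Central limit theorems for Poisson hyperplane tessellations. *Ann. Appl. Probab.* **16** 919–950.

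[8] Heinrich, L., Schmidt, H. and Schmidt, V. (2007). Limit theorems for functionals on the facets of stationary random tessellations. *Bernoulli* **13** 868–891.

[9] Host, B. and Kra, B. (2005). Nonconventional ergodic averages and nilmanifolds. *Ann. of Math.* **161** 397–488.

[10] Howe, R. and Moore, C.C. (1979). Asymptotic properties of unitary representations. *J. Funct. Anal.* **32** 72–96.

[11] Kallenberg, O. (1976, 1980, 1981). On the structure of stationary flat processes, I–III. *Z. Wahrsch. Verw. Gebiete* **37**, **52**, **56**.

[12] Kallenberg, O. (1977). A counterexample to R. Davidson's conjecture on line processes. *Math. Proc. Cambridge Philos. Soc.* **82** 301–307.

[13] Katok, A. and Thouvenot, J.-P. (1997). Slow entropy type invariants and smooth realization of commuting measure-preserving transformations. *Ann. Inst. H. Poincaré Probab. Statist.* **33** 323–338.

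[14] Krickeberg, K. (1974). Invariance properties of the correlation measure of line processes. In *Stochastic Geometry* (E.F. Harding and D.G. Kendall, eds.). Wiley.

[15] Last, G. and Penrose, M. (2017). *Lectures on the Poisson Process*. Cambridge Univ. Press.

[16] Marklof, J. (2013). Fine-scale statistics for the multidimensional Farey sequence. In *Limit Theorems in Probability, Statistics and Number Theory*. Springer.

[17] Papangelou, F. (1974). The conditional intensity of general point processes and an application to line processes. *Z. Wahrsch. Verw. Gebiete* **28** 207–226.

[18] Siegel, C.L. (1945). A mean value theorem in geometry of numbers. *Ann. of Math.* **46** 340–347.

[19] Tempelman, A. (1992). *Ergodic Theorems for Group Actions*. Kluwer.

[20] Varadarajan, V.S. (1963). Groups of automorphisms of Borel spaces. *Trans. Amer. Math. Soc.* **109** 191–220.
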